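\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\bx}{\mathbf x}
\newcommand{\e}{\mathrm e}

\title{\bfseries Shift invariance of $\Omega(n)$ on translates of\\ multiplicatively defined sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
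\noindent
Richter proved that the distribution of $\Omega(n)$, the number of prime factors of $n$, is asymptotically shift invariant. We prove this with the optimal error term when the number of prime factors of $n-\ell$ is prescribed. If $S=\{n\le N:\Omega(|n-\ell|)=k\}$ and $|f|\le 1$, then
\[
\frac1{|S|}\sum_{n\in S}f(\Omega(n)+1)=\frac1{|S|}\sum_{n\in S}f(\Omega(n))+O_A\Big(\frac1{\sqrt{\log\log N}}\Big)
\]
for every $1\le k\le A\log\log N$ and every $0<|\ell|\le N$. Arbitrary conditions on the small prime factors of $n-\ell$ may be added, as long as $|S|\ge N/(\log N)^A$.
\end{abstract}

\section{Introduction}

Write $\Omega(n)$ for the number of prime factors of $n$, with multiplicity, and put $\lambda(n)=(-1)^{\Omega(n)}$. The Prime Number Theorem amounts to saying that $\lambda$ has mean zero. Richter \cite{Ri} gave an elementary proof of the stronger statement
\begin{equation}\label{richter}
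\E_{n\le N}\,f(\Omega(n)+1)=\E_{n\le N}\,f(\Omega(n))+o(1),
\end{equation}
where $f$ is bounded and $\E$ denotes the average. This implies the ergodic theorem along $\Omega(n)$ of Bergelson and Richter \cite{BR}. By the Sathe--Selberg formula \cite{Se}, the largest error in \eqref{richter} over $|f|\le1$ has order $(\log\log N)^{-1/2}$.

It is much harder to decide whether \eqref{richter} persists when the factorization of a second integer $n-\ell$ is prescribed. Following Tao \cite{Tao} and Helfgott and Radziwi\l\l{} \cite{HR}, Charamaras and Richter \cite{CR} obtained a logarithmically averaged version on the set where $\Omega(n-1)=k$, for most $k=\log\log N+O(\sqrt{\log\log N})$. Wang and Yi \cite{WY} used OpenAI's proof of the two-point Chowla conjecture \cite{O1} to pass to ordinary averages. They prove asymptotic independence for a fixed shift, on average over $k$, with error $(\log\log\log N)^{5/2}(\log\log N)^{-1/2}$.

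For $k=1$, OpenAI \cite{O2} proved a Type~II estimate for shifted primes. L\"u, Wang and Wu \cite{LWW} showed that the M\"obius function has mean zero on the integers $p+2$, and remarked that a zero-free half-plane should allow large shifts. The preprint \cite{X} treats further multiplicative functions at shifted primes, including the local law of $\Omega(p+2)$; see also Walsh \cite{Wa} for divisor functions. We therefore claim no novelty for primes with a fixed shift.

In this paper we treat each individual $k\le A\log\log N$ and all shifts up to $N$, with the optimal error term. The result holds for a much larger class of conditions. Call $E\subset\N$ \emph{$y$-symmetric} if $pm\in E\Leftrightarrow p'm\in E$ for all $m\in\N$ and all primes $p,p'>y$.

\begin{Theorem}\label{main}
Let $A>0$, let $N$ be large, and let $\ell$ be an integer with $0<|\ell|\le N$. Let $E\subset\N$ be $N^{1/\log\log N}$-symmetric, and suppose that
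\[
S=\{1\le n\le N:\ |n-\ell|\in E\}
\]
has at least $N/(\log N)^A$ elements. Then for every $f\colon\Z\to\C$ with $|f|\le1$,
\begin{equation}\label{maineq}
\E_{n\in S}\,f(\Omega(n)+1)=\E_{n\in S}\,f(\Omega(n))+O_A\Big(\frac1{\sqrt{\log\log N}}\Big).
\end{equation}
\end{Theorem}

The case $E=\N$, $\ell=-1$ is \eqref{richter}. The set $E=\{r:\Omega(r)=k\}$ is $y$-symmetric for all $y$, and counting its elements $2^{k-1}p$ shows that the theorem applies to all $1\le k\le A\log\log N$, with $A+1$ in place of $A$.

Membership in $E$ may also depend in any way on the prime factors up to $N^{1/\log\log N}$. This threshold is nearly best possible. For $y=N^{\log\log\log N/\log\log N}$ there are $N(\log N)^{-1+o(1)}$ integers $r<N$ that are $y$-smooth, and every set of them is $y$-symmetric. Keeping those with the more common value of $\lambda(r+1)$ violates \eqref{maineq}.

We deduce Theorem~\ref{main} from the fact that the distribution of $\Omega(n)$ has a large Poisson factor, up to a much smaller error.

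\begin{Theorem}\label{poisson}
In the setting of Theorem~\ref{main}, let $\cQ_0$ be the set of primes $q\nmid\ell$ with $(\log N)^{0.02}<\log q\le(\log N)^{0.1}$. Let $\mu=\sum_{q\in\cQ_0}1/q\sim0.08\log\log N$, and let $X(n)$ count the primes in $\cQ_0$ dividing $n$. There is $\delta_A>0$ such that for $|f|\le1$,
\[
\E_{n\in S}\,f(\Omega(n))=\E_{n\in S}\sum_{j\ge0}e^{-\mu}\frac{\mu^j}{j!}\,f(\Omega(n)-X(n)+j)+O_A\big((\log N)^{-\delta_A}\big).
\]
\end{Theorem}

For example, take $f(j)=(-1)^j$ and $\ell=N$. For some absolute $\delta>0$ and all large $N$ we get
\[
\sum_{p<N}\lambda(N-p)\ll\frac N{(\log N)^{1+\delta}},\qquad \sum_{n<N}\lambda(n)\lambda(N-n)\ll\frac N{(\log N)^{\delta}}.
\]
Theorem~\ref{main} also extends the Bergelson--Richter theorem to the sets $S$. In a uniquely ergodic system every weak limit of the empirical measures of $(T^{\Omega(n)}x)_{n\in S}$ is invariant, so these points equidistribute. In the two cases of most interest we obtain a local law and the exact constant in \eqref{maineq}.

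\begin{Corollary}\label{local}
Let $S=\{n\le N:\Omega(|n-\ell|)=k\}$, where either $k=1$ and $0<|\ell|\le N$, or $|\ell|=1$ and $1\le k\le A\log\log N$. Put $\sigma=\sqrt{\log\log N}$. Uniformly in $j$, $k$ and $\ell$,
\[
\frac{|\{n\in S:\Omega(n)=j\}|}{|S|}=\frac{e^{-(j-\sigma^2)^2/2\sigma^2}+o(1)}{\sigma\sqrt{2\pi}},
\]
and the supremum over $|f|\le1$ of the error in \eqref{maineq} is $(\sqrt{2/\pi}+o(1))/\sigma$.
\end{Corollary}

For two consecutive integers this confirms, for every pair of typical values, the local independence predicted in \cite[\S1.3]{CR}. We do not treat $k$ of larger order than $\log\log N$. Some restriction on $k$ is needed, since $S$ can be a single point.

As in \cite{Ri}, the proof compares two families of divisors of equal size whose numbers of prime factors differ. We arrange the comparison as a Stein--Chen identity; Stein's method was applied to prime factors by Harper \cite{Ha}. The main work is a Type~II estimate. Its framework is due to OpenAI \cite{O2}, building on \cite{HR,Pi}: the determinant graph, the padding by auxiliary primes, the Diophantine conditions, and the model of random lines. The new step is to make one prime much larger than the others. The matrix Chernoff inequality, applied to a random submatrix in the spirit of \cite{RV}, then replaces the analysis of long closed walks. This makes the argument short enough to give in full, and uniform in $\ell$.

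We quote only one recent result.

\begin{Theorem}[OpenAI \cite{O3}]\label{QRH}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{Theorem}

For $|\ell|\le(\log N)^A$, and so for every fixed shift, we give a proof that does not use Theorem~\ref{QRH}.

\section{The proof}

From now on $\ell,E,S$ are as in Theorem~\ref{main}, $L=\log N$ and $y=N^{1/\log L}$. Implied constants may depend on $A$. We write $L^{-\infty}$ for a quantity that is $O_B(L^{-B})$ for every $B$. In this section $\Prob$ and $\E$ refer to a uniformly random $n\in S$. The number of primes in a set $\cQ$ dividing $n$ is $\omega_\cQ(n)$, the divisor function is $\tau$, the distance from $\theta$ to $\Z$ is $\|\theta\|$, and $\e(\theta)=e^{2\pi i\theta}$.

We first need to know that small primes divide the elements of $S$ with the expected frequency.

\begin{Proposition}\label{level}
We have
\[
\sum_{d\le N^{1/10},\ (d,\ell)=1}\Big|\Prob(d\mid n)-\frac{\Prob((n-\ell,d)=1)}{\varphi(d)}\Big|\ll L^{-\infty}.
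\]
\end{Proposition}

If all prime factors of $d$ exceed $z\ge L^2$, then $\Prob((n-\ell,d)>1)\ll L^{A+1}/z$ and $d/\varphi(d)=1+O(L/z)$. Hence
\begin{equation}\label{indep}
\sum_{\substack{d\le N^{1/10},\ (d,\ell)=1\\ p\mid d\Rightarrow p>z}}\Big|\Prob(d\mid n)-\frac1d\Big|\ll\frac{L^{A+2}}z+L^{-\infty}.
\end{equation}

Put $K=\lceil50A\rceil+225$. Let $\cQ(s,t)$ be the set of primes $q\nmid\ell$ with $L^s<\log q\le L^t$, so that $\cQ_0=\cQ(0.02,0.1)$. Define
\[
\cQ_i=\cQ\Big(\frac{2i-1}{200K},\frac{2i}{200K}\Big)\quad(1\le i\le K),\qquad \cQ_{K+1}=\cQ(0.2,0.3).
\]
All these primes exceed $Q_*=\exp(L^{1/(200K)})$. Set $\kappa(1)=-1$ and $\kappa(c)=1/\mu$ for $c\in\cQ_0$, so that
\begin{equation}\label{balance}
\sum_c\frac{\kappa(c)}c=0.
\end{equation}
Consider the integers $a=p\,c\,q_1\cdots q_K$ with $q_i\in\cQ_i$, $c\in\{1\}\cup\cQ_0$, and $p\nmid\ell$ a prime such that $L^{0.2}<\log(pc)\le L^{0.3}$. This factorization is unique, and we put
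\[
\eta(a)=\kappa(c)\frac{\log p}{\log(pc)}.
\]
For all other $a$ let $\eta(a)=0$. The next proposition carries most of the weight of the paper.

\begin{Proposition}\label{key}
We have $\displaystyle\sum_h\Big|\sum_a\eta(a)1_S(ah)\Big|\ll NL^{-A-1}$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{poisson} assuming Propositions~\ref{level} and~\ref{key}]
Write $Z=\Omega-X$. We claim that for all $g\colon\Z^2\to\C$ with $|g|\le1$,
\begin{equation}\label{stein}
\E\big[Xg(Z,X)-\mu g(Z,X+1)\big]\ll L^{-1/(500K)}.
\end{equation}
Define
\[
F(h)=\frac{g(Z(h)+K+1,\,X(h)+1)}{\prod_{i=1}^{K+1}(\omega_{\cQ_i}(h)+1)}.
\]
Let $\eta_0(pcq_1\cdots q_K)=\kappa(c)$ for $p\in\cQ_{K+1}$ and $c,q_i$ as above, and let $\eta_0=0$ elsewhere. Suppose that $n$ has a prime factor in each of $\cQ_1,\dots,\cQ_{K+1}$ and is not divisible by the square of a prime exceeding $Q_*$. Counting the choices of $p,c,q_1,\dots,q_K$ gives
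\begin{equation}\label{ramare}
X(n)g(Z(n),X(n))-\mu g(Z(n),X(n)+1)=\mu\sum_{ah=n}\eta_0(a)F(h).
\end{equation}

Only $O(N/Q_*)$ integers are divisible by such a square, and both sides of \eqref{ramare} are always at most $L^{O(1)}$, so these integers can be ignored. If $n$ has no prime factor in some $\cQ_i$, the right side vanishes. By \eqref{indep} and the Bonferroni inequality of depth $2\lceil L^{1/2}\rceil$, this has probability at most
\[
\sum_{i=1}^{K+1}\prod_{q\in\cQ_i}(1-1/q)+L^{-\infty}\ll L^{-1/(200K)}.
\]
Also $\E X^2\ll\mu^2$ by \eqref{indep}. So, by Cauchy--Schwarz, the averages of the two sides of \eqref{ramare} differ by $O(\mu L^{-1/(400K)})$.

Since $\log c\le L^{0.1}$ and $\log p\gg L^{0.2}$, Mertens' estimates give
\[
\sum_a\frac{|\eta_0(a)-\eta(a)|}a\ll L^{-0.1}(\log L)^K.
\]
By \eqref{indep}, replacing $\eta_0$ by $\eta$ changes the average of the right side of \eqref{ramare} by $O(L^{-0.09})$. After this replacement the average is $O(\mu/L)$ by Proposition~\ref{key}. This proves \eqref{stein}.

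Let $\pi_\mu$ be the Poisson distribution with mean $\mu$. For each $z$, the Stein--Chen equation
\[
\mu g(z,j+1)-jg(z,j)=f(z+j)-\sum_i\pi_\mu(i)f(z+i)\qquad(j\ge0)
\]
has a solution bounded by an absolute constant \cite[Lemma~1.1.1]{BHJ}. Inserting it in \eqref{stein} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\nu(j)=\Prob(\Omega(n)=j)$ and $\nabla\nu(j)=\nu(j)-\nu(j-1)$. By Theorem~\ref{poisson}, $\nu$ is within $O(L^{-\delta_A})$ in the $\ell^1$ norm of the convolution of $\pi_\mu$ with a probability measure. We have $\|\nabla\pi_\mu\|_1=2\max\pi_\mu\ll\mu^{-1/2}$ and $\|\nabla^2\pi_\mu\|_1\le\|\nabla\pi_{\mu/2}\|_1^2$. Hence
\begin{equation}\label{diffs}
\|\nabla\nu\|_1\ll(\log L)^{-1/2},\qquad\|\nabla^2\nu\|_1\ll(\log L)^{-1}.
\end{equation}
The first bound is \eqref{maineq}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
Enlarge $A$ so that $|S|\ge NL^{-A}$. In both cases all but $O(L)$ elements of $S$ are coprime to $\ell$. Let $X^*(n)$ count the primes $q\nmid\ell$ in $(L^{A+3},y]$ dividing $n$. By \eqref{indep}, each fixed moment of $X^*$ is within $O(1/L)$ of that of a sum of independent Bernoulli variables with means $1/q$. These means add up to $\sigma^2+O(\log\sigma)$.

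Proposition~\ref{level}, applied to the other prime powers up to $N^{1/10}$, gives $\E(\Omega-X^*)\ll\log\sigma$. Here larger primes contribute at most $10$, and larger proper prime powers contribute $o(1)$ by trivial counting. So $(\Omega(n)-\sigma^2)/\sigma$ tends in distribution to a standard Gaussian. By \eqref{diffs}, $\nu$ varies by $O(\epsilon/\sigma)$ on an interval of length $h=\lceil\epsilon\sigma\rceil$. Averaging over such intervals and letting $\epsilon\to0$ gives the local law.

Again by \eqref{diffs},
\[
\|\nabla\nu\|_1=\frac1h\sum_j|\nu(j)-\nu(j-h)|+O(h/\sigma^2).
\]
By the local law and Scheff\'e's lemma, the sum tends to $\epsilon\sqrt{2/\pi}+O(\epsilon^2)$. Letting $\epsilon\to0$ gives the second claim.
\end{proof}

\section{Proof of Propositions~\ref{level} and~\ref{key}}

The symmetry of $E$ enters only through the following decomposition. Let $\cM$ be the set of primes in $(y,\sqrt{2N}]$ that do not divide $\ell$.

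\begin{Lemma}\label{decomp}
There are real functions $\gamma,\beta,w_0$ with $|\gamma|\le\tau$, $|\beta|\le1$ and $\sum_{r\le2N}w_0(r)^2\ll NL^{-\infty}$ such that
\[
1_E(r)=\sum_{d\mid r,\ d\le N^{1/10}}\gamma(d)+\sum_{mv=r,\ m\in\cM}\beta(v)+w_0(r)\qquad(1\le r\le2N).
\]
\end{Lemma}

\begin{proof}
Let $s(r)$ be the largest $y$-smooth divisor of $r$, and fix a prime $p_0>y$. Let $\gamma$ be supported on the $y$-smooth numbers and defined there by $\sum_{d\mid s}\gamma(d)=1_E(p_0s)$. Put
\[
\beta(v)=\frac{1_E(p_0v)-1_E(p_0s(v))}{\omega_\cM(v)+1}.
\]
The identity then defines $w_0$, and $w_0(r)\ll\tau(r)^2$.

Suppose that $s(r)\le N^{1/10}<r$, and that no prime $p>y$ satisfies $p^2\mid r$ or $p\mid(r,\ell)$. Then the first sum equals $1_E(p_0s(r))$. If $\omega_\cM(r)=0$, then $r/s(r)$ is prime, so this is $1_E(r)$. Otherwise the second sum equals $1_E(r)-1_E(p_0s(r))$. In both cases $w_0(r)=0$.

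By Cauchy--Schwarz it remains to see that only $NL^{-\infty}$ integers were excluded. This is clear except for the condition $s(r)>N^{1/10}$. With $u=\log L$ and $\epsilon=\log u/\log y$, Rankin's method bounds the proportion of these $r$ by
\[
N^{-\epsilon/10}\prod_{p\le y}(1-p^{\epsilon-1})^{-1}\ll u^{-u/10}Le^{O(u)}\ll L^{-\infty}.\qedhere
\]
\end{proof}

Next we recall the bilinear Bombieri--Vinogradov theorem \cite[Theorem~17.4]{IK}. The form below follows in the usual way: the condition $mv\in I$ is removed by cutting the range of $m$ into short intervals, and the weight $\tau(d)$ by Cauchy--Schwarz.

\begin{Lemma}\label{BV}
Let $|\alpha|,|\beta|\le1$, with $\alpha$ supported on $(M,2M]$ and $\exp(L^{0.1})\le M\le N^{0.6}$. Suppose that $\alpha\chi$ has sum $O(ML^{-\infty})$ over every interval, for all nonprincipal characters $\chi$ of modulus at most $N$ and conductor at most any fixed power of $L$. Then for $N^{0.9}\le N'\le2N$ and every interval $I\subset[1,N']$,
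\[
\sum_{d\le N^{1/10}}\tau(d)\max_{(b,d)=1}\bigg|\sum_{mv\in I}\alpha(m)\beta(v)\Big(1_{mv\equiv b\ (d)}-\frac{1_{(mv,d)=1}}{\varphi(d)}\Big)\bigg|\ll N'L^{-\infty}.
\]
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{level}]
Insert Lemma~\ref{decomp} in
\[
\sum_{n\le N,\ n\ne\ell}1_E(|n-\ell|)\Big(1_{d\mid n}-\frac{1_{(n-\ell,d)=1}}{\varphi(d)}\Big).
\]
A term $1_{d'\mid n-\ell}$ contributes $0$ if $(d,d')>1$ and $O(\tau(d))$ otherwise. So the first part contributes $N^{1/5+o(1)}$ after summing over $d$. For the second part, use Lemma~\ref{BV} and the Siegel--Walfisz theorem, for each dyadic range of $m$ and each sign of $n-\ell$. The third part contributes $\ll\sum_n|w_0(|n-\ell|)|(\tau(n)+L)\ll NL^{-\infty}$.
\end{proof}

A \emph{piece} of $\eta$ is a nonzero restriction of $\eta$ to dyadic ranges $Y<a\le2Y$ and $Q_i<q_i\le2Q_i$ $(1\le i\le K)$. There are $O(L^{1+K/100})$ pieces. In each of them $L^{0.2}\le\log Y\le2L^{0.3}$ and $a/p=Y^{o(1)}$.

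\begin{Lemma}\label{chars}
Let $\eta_1$ be a piece, $I$ an interval, $\chi$ a character of modulus at most $N^2$, and $|\xi|\le N^2$. Then
\[
\sum_{a\in I}\eta_1(a)\chi(a)a^{-i\xi}\ll YL^{-\infty}.
\]
If $|\xi|$ and the conductor of $\chi$ are at most a fixed power of $L$, this does not depend on Theorem~\ref{QRH}.
\end{Lemma}

\begin{proof}
Let $\delta_\chi$ be $1$ for principal $\chi$ and $0$ otherwise. For $\exp(L^{0.1})\le x\le N$,
\[
\sum_{p\le x,\ p\nmid\ell}\chi(p)p^{-i\xi}\log p=\delta_\chi\int_0^xu^{-i\xi}\,du+O(xL^{-\infty}).
\]
In general this follows from Theorem~\ref{QRH} and Perron's formula, with error $O(x^{9/10}L^2)$. In the restricted range it follows from the Siegel--Walfisz theorem.

Fix $q_1,\dots,q_K$ and let $b$ be their product. Then $pc$ runs through an interval $I'\subset(Y/b,2Y/b]$ that does not depend on $c$. Partial summation gives
\[
\sum_{p\nmid\ell,\ pc\in I'}\frac{\log p}{\log(pc)}\chi(pc)(pc)^{-i\xi}=\delta_\chi\frac{\chi(c)}c\int_{I'}\frac{u^{-i\xi}}{\log u}\,du+O\Big(\frac Y{bc}L^{-\infty}\Big).
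\]
For principal $\chi$, \eqref{balance} gives $\sum_c\kappa(c)\chi(c)/c\ll L/Q_*$. Now sum over $c$ and $b$.
\end{proof}

Our Type~II estimate is as follows.

\begin{Proposition}\label{typeII}
Let $\eta_1$ be a piece, let $y\le M\le\sqrt{2N}$, and let $NL^{-A-5}\le MV\le2N$. Let $\alpha$ be the indicator function of the elements of $\cM$ in a subinterval of $(M,2M]$. Let $\beta\colon\Z\to[-1,1]$ be supported on $(V,2V]$ or on $[-2V,-V)$, and put $w(r)=\sum_{mv=r}\alpha(m)\beta(v)$. Then
\[
\Sigma:=\sum_{h\in\Z}\Big|\sum_a\eta_1(a)w(ah-\ell)\Big|^2\ll NYL^{2-K/10}.
\]
\end{Proposition}

\begin{proof}[Proof of Proposition~\ref{key} assuming Proposition~\ref{typeII}]
We must bound $\sum_{a,h}F(h)\eta(a)1_S(ah)$ for $|F|\le1$. Insert Lemma~\ref{decomp} with $r=|ah-\ell|$. Each $n\le N$ has at most $L^{K+2}$ divisors in the support of $\eta$, so $w_0$ contributes $NL^{-\infty}$.

Up to a negligible term from $ah=\ell$, the first part is
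\[
\sum_{d\le N^{1/10}}\gamma(d)\sum_{ah\le N,\ ah\equiv\ell\ (d)}\eta(a)F(h).
\]
Put $g=(d,\ell)$. As $(a,\ell)=1$, we have $h=gh'$, and $ah'$ lies in the reduced class $\ell/g$ modulo $d/g$. Apply Lemma~\ref{BV} to each piece with $N'=N/g$. Lemma~\ref{chars} with $\xi=0$ verifies its hypothesis, and for principal $\chi$ it shows that the main terms are negligible too. Since $\sum_g\tau(g)/g\ll L^2$, this part is $O(NL^{-\infty})$.

In the second part write $ah-\ell=mv$, where $v$ may be negative. Put $\delta=L^{-A-4}$ and cut the range of $m$ into $O(L^{A+5})$ intervals $(M,(1+\delta)M]$. Replace the condition $1\le mv+\ell\le N$ by $1\le Mv+\ell\le N$, with $F$ extended by zero, and drop the terms with $M|v|\le\delta N$. This affects only terms with $ah$ within $O(\delta N)$ of $0$, $N$ or $\ell$. Each value of $mv$ occurs at most $L$ times, so the cost is $\ll L\sum_a|\eta(a)|\delta N/a\ll NL^{-A-2}$.

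Now split $v$ into $O(L)$ dyadic ranges and $\eta$ into pieces. Since $h\ll N/Y$, Cauchy--Schwarz and Proposition~\ref{typeII} bound each resulting sum by $O(NL^{1-K/20})$. The total is $O(NL^{A+8-K/25})$, which suffices by the choice of $K$.
\end{proof}

\section{Proof of Proposition~\ref{typeII}}

From here on $a,a'$ lie in the support of $\eta_1$. Note that $|w|\le L$. Put
\[
C(a,a',t)=\sum_{ar-a'r'=\ell t}w(r)w(r')=\sum_{amv'-a'm'v=\ell t}\alpha(m)\alpha(m')\beta(v)\beta(v').
\]
We will repeatedly use the trivial count:
\begin{equation}\label{trivial}
\text{the last sum has $O(L^2N(a,a')/Y)$ nonzero terms, and none unless $(a,a')\mid t$.}
\end{equation}
When $\Sigma$ is expanded, the sum over $h$ attached to $a,a'$ is $O(L^2N/Y)$. If $(a,a')=1$, it equals $C(a,a',a'-a)$.

Let $R=L^{4K+4}$ and $H=\lfloor Y/R\rfloor$. With $c_q$ the Ramanujan sum, define for $s\in\Z$
\[
\cK(s)=\frac{1_{1\le s\le H}}H\sum_{q\le R}c_q(s),\qquad\cE(s)=1_{s=0}-\cK(s).
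\]
Then $|\cK|\le R^2/H$. Only $O(Y^2/Q_*)$ pairs $a,a'$ have a common factor, and $H$ consecutive integers include $O(H/Q_*)$ that are not coprime to $aa'$. So \eqref{trivial} gives $\Sigma=\Sigma_1+\Sigma_2+O(NYL^{-\infty})$, where
\begin{align*}
\Sigma_1&=\sum_{a,a',t}\eta_1(a)\eta_1(a')\cK(t+a-a')C(a,a',t),\\
\Sigma_2&=\sum_{(a,a')=(t,aa')=1}\eta_1(a)\eta_1(a')\cE(t+a-a')C(a,a',t).
\end{align*}
In both sums $|t|\le2Y$.

\begin{Lemma}\label{major}
We have $\Sigma_1\ll NYL^{-\infty}$.
\end{Lemma}

\begin{proof}
Consider the terms belonging to one $q\le R$. With $x=ar$ and $x'=a'r'$, the argument of $\cK$ is $s=(x-x')/\ell+a-a'$. Fix a large $B$ and put $\delta=L^{-B}$ and $T=YMV/(\delta|\ell|H)$. Then $\max(1,MV/|\ell|)\le T\le NL^{O_B(1)}$.

Cut $(Y,2Y]$ into intervals $I$ of length $\delta H$. Given $\vartheta\in[0,1]$, sort the pairs $(a,r)$ into cells according to
\[
I\ni a,\qquad a\bmod q,\qquad x\bmod\ell q,\qquad\lfloor T\log|x|+\vartheta\rfloor .
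\]
On a product of two cells, $1_{\ell\mid x-x'}c_q(s)$ is constant and $s$ varies by $O(\delta H)$. Extend the sum to the whole of each product on which $1\le s\le H$ holds somewhere. The new terms have $s$ within $O(\delta H)$ of $0$ or $H$. By \eqref{trivial} they contribute
\[
\ll\frac RH\cdot\frac{L^2N}Y\sum_{a,a'}\big(\delta H+(a,a')\big)\ll\delta RL^2NY.
\]
Each cell is paired with $L^{O_B(1)}$ others. Since $B$ is arbitrary, it suffices to show, for fixed $I$ and $a\bmod q$, that
\[
\mathcal V:=\int_0^1\sum_{\rm cells}\Big|\sum_{(a,r)\in\rm cell}\eta_1(a)w(r)\Big|^2d\vartheta\ll NY^2L^{-\infty}.
\]

Group the cells by $g=(x,\ell q)=(r,\ell q)$ and put $d=|\ell|q/g$. Orthogonality of characters and Plancherel's theorem in the variable $\log|x|$ give
\[
\mathcal V\ll\sum_{g\mid\ell q}\frac1{T\varphi(d)}\sum_{\chi\bmod d}\int_{\mathbb R}|\cH(\xi)\cG(\xi)|^2\min(1,T^2/\xi^2)\,d\xi.
\]
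Here $\cH(\xi)=\sum_a\eta_1(a)\chi(a)a^{-i\xi}$, with $a$ in the fixed interval and class, and $\cG(\xi)=\sum_rw(gr)\chi(r)|r|^{-i\xi}$. For $T'\ge T$ the mean value theorem \cite[Theorem~6.4]{Mo} gives
\begin{equation}\label{mvt}
\frac1{\varphi(d)}\sum_\chi\int_{-T'}^{T'}|\cG(\xi)|^2d\xi\ll\Big(T'+\frac{MV}{gd}\Big)\sum_rw(gr)^2\ll\frac{T'L^2N}g.
\end{equation}
Together with $\cH\ll Y$, this shows that $|\xi|>N^{1.1}$ contributes negligibly. For $|\xi|\le N^{1.1}$ we have $\cH\ll YL^{-\infty}$ by Lemma~\ref{chars}, after detecting $a\bmod q$ with characters. So \eqref{mvt} completes the proof.

This was our only use of Theorem~\ref{QRH}. For $|\ell|\le L^A$ we can avoid it by arguing as in \cite{MR}. In this case $g,d\le L^{O(1)}$. Fix $B'$ and let $\mathcal T$ be the set of $|\xi|\le N^{1.1}$ with $|\cH(\xi)|>YL^{-B'}$. As $B'$ is arbitrary, \eqref{mvt} leaves only $\mathcal T$ to be treated.

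For $j=\lceil2L/\log Y\rceil\le3L^{0.8}$, the coefficients of $\cH^j$ are at most $j^{(K+2)j}=N^{o(1)}$. The mean value theorem for $\cH^j$ therefore shows that $\mathcal T$ has measure at most $N^{o(1)}$. Factor $\cG=\cG_1\cG_2$, where
\[
\cG_1=\sum_m\alpha(m)\chi(m)m^{-i\xi},\qquad\cG_2=\sum_v\beta(gv)\chi(v)|v|^{-i\xi}.
\]
By the second assertion of Lemma~\ref{chars}, $|\xi|$ exceeds every fixed power of $L$ on $\mathcal T$. Since $M\ge y$, the Vinogradov--Korobov region and Siegel's theorem give $\cG_1\ll ML^{-\infty}$ there.

For $V'=V/g\ge N^{0.49}$ and $|\xi|\le2N^{1.1}$, van der Corput's method gives
\[
\sum_{V'<v\le2V'}v^{i\xi}\ll\frac{V'}{1+|\xi|}+V'^{1/2}N^{1/5}.
\]
By duality and Schur's test, $\int_{\mathcal T}|\cG_2|^2\ll V^2L$. Hence $\mathcal T$ contributes $\ll T^{-1}(YMV)^2L^{-\infty}\ll NY^2L^{-\infty}$.
\end{proof}

To treat $\Sigma_2$ we write it as a bilinear form on a graph. Colour every prime red or blue, independently and with equal probability. For squarefree $a,a'$, the expectation of $2^{\Omega(aa')}1_{a\text{ red}}1_{a'\text{ blue}}$ is $1_{(a,a')=1}$, where an integer has a colour if all its prime factors do. So we may fix a colouring and replace $\eta_1(a)\eta_1(a')$ by $\eta_+(a)\eta_-(a')$. Here $|\eta_\pm|\le1$, and $\eta_+$ and $\eta_-$ live on the red and blue integers in the support of $\eta_1$, respectively.

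Put $J=\lfloor L^{0.2}\rfloor$ and $G=\lceil\exp(L^{0.35})\rceil$. Let $\mathcal R_i$ be the set of all primes in $(Q_i,2Q_i]$ not dividing $\ell$. These sets are disjoint from each other and from $\cQ_0$. A \emph{pad} is a product $D$ of $J$ distinct primes from each $\mathcal R_i$. Let $\cN$ be the number of pads.

For each term of $\Sigma_2$, all but a proportion $L^{-\infty}$ of the pads are coprime to $aa'vv'$. By \eqref{trivial} we may therefore insert the factor $\cN^{-1}\sum_D1_{(D,aa'vv')=1}$ at a cost of $NYL^{-\infty}$. We split this sum into $O(L)$ ranges $\Delta<D\le2\Delta$, and from now on pads lie in one such range. Note that $\Delta Y=G^{o(1)}$.

A \emph{label} is an integer $\Pi=Da$ with $D$ a pad and $(D,a)=1$. It determines $p$, its largest prime factor, and it has at most $(J+1)^K$ such factorizations. The number of labels is at most
\begin{equation}\label{labels}
\frac{2Y}{Q_1\cdots Q_K}\prod_{i=1}^K\binom{|\mathcal R_i|}{J+1}\ll\cN YJ^{-K}.
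\end{equation}
If $\Pi=Da$ and $\Pi'=Da'$ are labels with $a$ red and $a'$ blue, then $D=(\Pi,\Pi')$, and for $t\in\Z$ we define
\[
\Phi(\Pi,\Pi',Dt)=\eta_+(a)\eta_-(a')\cE(t+a-a').
\]
In all other cases $\Phi=0$.

A \emph{state} is a label $\Pi$ together with a primitive vector $\bx=(u,v)=(\Pi m,v)$, where $\alpha(m)\beta(v)\ne0$. Thus $(u,\ell)=1$ and $U<u\le8U$ with $U=\Delta YM$. The equation $amv'-a'm'v=\ell t$ says that $\det(\bx,\bx')=\ell Dt$, for $\bx=(Dam,v)$ and $\bx'=(Da'm',v')$. Given this equation, both vectors are primitive if and only if $(D,vv')=(t,aa')=1$; here we use that $m,m'$ are primes exceeding $2Y$. So Proposition~\ref{typeII} will follow once we show that
\begin{equation}\label{goal}
\sum_{\text{states }(\bx,\Pi),\,(\bx',\Pi')}\beta(v)\beta(v')\,\Phi\big(\Pi,\Pi',\det(\bx,\bx')/\ell\big)\ll\cN NYLJ^{-K/2}.
\end{equation}

We compare the matrix in \eqref{goal} with a random one. For real $\rho$, call $(\rho,\Pi)$ \emph{$\epsilon$-generic} if
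\begin{equation}\label{generic}
\Big\|s\rho\,\frac\Pi{pb}\Big\|\ge\epsilon\qquad\text{whenever }1\le s\le Y^{1/10},\quad b\mid\Pi/p,\quad b\le Y^{1/100}.
\end{equation}
For $\rho\in[0,1]$ let $\phi(z)=z_1+\rho z_2$. Let $\mathcal Z_\rho$ be the set of primitive $z\in\Z^2$ with $1/10\le\phi(z)\le10$ and $|z_2|\le512\Delta Y$. For such $z$ choose $z^*\in\Z^2$ with $\det(z,z^*)=1$, and put $\rho_z=\phi(z^*)/\phi(z)$. Modulo $1$ this does not depend on the choice.

Suppose we are given, for every prime $q$, a sublattice $\Lambda_q\subset\Z^2$ of index $q$. Let $\mathbf A_\rho(\Lambda)$ be the matrix with entries $\Phi(\Pi,\Pi',\det(z,z'))$, indexed by the pairs $(z,\Pi)$ such that
\[
z\in\mathcal Z_\rho,\qquad(\rho_z,\Pi)\text{ is $Y^{-1/3}$-generic},\qquad z\in\Lambda_q\text{ for all }q\mid\Pi.
\]
There are $G^{o(1)}$ possible indices. The shift $\ell$ no longer appears in the determinant.

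\begin{Proposition}\label{random}
Choose the $\Lambda_q$ independently and uniformly among the $q+1$ possibilities. There is $\Gamma\asymp LJ^{K/2}$ such that, for every $\rho$, the operator norm of $\mathbf A_\rho(\Lambda)$ is at most $\Gamma$ with probability at least $1-e^{-L/2}$.
\end{Proposition}

\begin{proof}[Proof of \eqref{goal} assuming Proposition~\ref{random}]
For a state $(\bx,\Pi)$ let $\bx^*=(u^*,v^*)$ be the integer vector with $\det(\bx,\bx^*)=\ell$ and $0\le u^*<u$. Then $u^*v\equiv-\ell\pmod u$ and $(u,u^*)=1$. The vectors $\bx,\bx^*$ form a basis of the lattice $\{\bx':\ell\mid\det(\bx,\bx')\}$. In particular, $\ell\mid\det(\bx,\bx')$ is an equivalence relation on states.

\emph{Step 1: we discard the states for which $(u^*/u,\Pi)$ is not $2Y^{-1/3}$-generic.}
By symmetry it is enough to consider the first state in \eqref{goal}. Fix $D,a,a',t,m$, and let $p'$ be the largest prime factor of $a'$. The bad values of $u^*/u$ lie in $G^{o(1)}$ intervals of total length at most $Y^{-1/5}$. Cover them by $O(GY^{-1/5})$ intervals of length $1/G$.

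We have $\bx'=j\bx+Dt\bx^*$ with $j=-Dtu^*/u+O(1)$, so $j$ takes $O(1)$ values on each covering interval. Since $p'\mid ju+Dtu^*$ and $p'\nmid Dt$, each $j$ confines $u^*$ to one class modulo $p'$.

We use a standard consequence of Weil's bound for Kloosterman sums (see \cite{Sh}). If $I_1,I_2$ are progressions of at most $u$ terms with differences coprime to $u$, then $u^*v\equiv-\ell\pmod u$ has $O(|I_1||I_2|/u+u^{2/3})$ solutions in $I_1\times I_2$. As $V\ge u^{0.9}$ and $u\ge y$, each covering interval therefore gives
\[
\ll\frac V{Gp'}+\Big(1+\frac Vu\Big)u^{2/3}\ll\frac V{Gp'}
\]
terms. We have $p'=Y^{1-o(1)}$ and $\sum_s|\cE(s)|\ll R^2$. Summing over the intervals and over $D,a,a',t,m$ gives $\cN NY^{4/5+o(1)}$, which is acceptable.

\emph{Step 2: we discard the states whose neighbourhood has large norm.}
For coprime $u,u^*$ with $U<u\le8U$ and $0\le u^*<u$, put
\[
\rho=\lfloor Gu^*/u\rfloor/G,\qquad\Lambda_q=\{z:q\mid uz_1+u^*z_2\},\qquad\mathbf A(u,u^*)=\mathbf A_\rho(\Lambda).
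\]
Let $k=\lceil L^{0.4}\rceil$. For fixed $\rho$, the trace of $(\mathbf A\mathbf A^{\mathsf T})^k$ is a sum of at most $G^k$ terms. Each is a constant of size at most $1$ times the indicator that $\Lambda_q$ takes a prescribed value for all $q$ dividing some squarefree $d$.

This event confines $(u,u^*)$ to a lattice of index $d$. The pairs with a given $\rho$ lie in a convex region $\mathcal C$ of diameter $O(U)$. By M\"obius inversion, the number of coprime pairs in the region and the lattice is
\[
\frac6{\pi^2}\operatorname{area}(\mathcal C)\prod_{q\mid d}\frac1{q+1}+O(U\log U).
\]
The product is the probability of the same event in Proposition~\ref{random}. Since $G^{k+1}\le\exp(L^{0.8})$ and $U\ge y$, we obtain
\[
\sum_{u,u^*}\|\mathbf A(u,u^*)\|^{2k}\ll U^2\big(G\Gamma^{2k}+G^ke^{-L/2}\big)+G^{k+1}U\log U\ll U^2G\Gamma^{2k}.
\]
So $\|\mathbf A(u,u^*)\|>2\Gamma$ for only $O(U^2G^{-3})$ pairs. A pair determines $v$ modulo $u$. Also $U=MG^{o(1)}$ and $M\le VL^{O(1)}$. Hence these pairs account for $O(NG^{-2})$ states. Each state occurs in at most $G$ nonzero terms of \eqref{goal}, so we may discard them.

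\emph{Step 3: the remaining matrix has norm at most $6\Gamma$.}
Nonzero entries join equivalent states whose slopes $v/u$ differ by at most $\delta=4|\ell|\Delta Y/U^2$. Split each equivalence class by slope into intervals of length $\delta$. The matrix is then block tridiagonal.

Consider a nonempty block, and let $\bx_0=(u_0,v_0)$ belong to one of its states. Every state of the block has $\bx=z_1\bx_0+z_2\bx_0^*$ with $z$ primitive, $|z_2|\le512\Delta Y$ and $z_1+z_2u_0^*/u_0=u/u_0\in[1/8,8]$. Moreover $\det(\bx,\bx')=\ell\det(z,z')$, and $q\mid u$ if and only if $z\in\Lambda_q$.

For $\rho=u_0^*/u_0$ we have $\rho_z\equiv u^*/u\pmod1$. Rounding $\rho$ as in Step~2 changes $\phi(z)$ by $G^{-1+o(1)}$ and $\rho_z$ by $O(1/G)$. So after rounding $z\in\mathcal Z_\rho$, and $(\rho_z,\Pi)$ is $Y^{-1/3}$-generic by Step~1. The block is therefore a submatrix of $\mathbf A(u_0,u_0^*)$, and has norm at most $2\Gamma$ by Step~2.

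By \eqref{labels} there are $O(\cN NYJ^{-K})$ states. Multiplying by $6\Gamma$ gives \eqref{goal}.
\end{proof}

\section{Proof of Proposition~\ref{random}}

In this section we write $a=pb$ and $a'=p'b'$, so that $b,b'=Y^{o(1)}$. Call a prime \emph{small} if it is at most $\exp(L^{0.1})$. All prime factors of a label except $p$ are small.

The probability that some $z\in\mathcal Z_\rho$ lies in $\Lambda_q$ for more than $L$ small primes is at most $G(\log L)^{\lceil L\rceil}/\lceil L\rceil!\le e^{-L}$. Fix the lattices at the small primes so that this does not happen. We use no other property of them.

Define a matrix $\mathbf B$ in the same way as $\mathbf A_\rho(\Lambda)$, but without the condition $z\in\Lambda_p$. Keep only the rows with $p$ red and the columns with $p'$ blue, since the others vanish. The \emph{class} of an index $(z,\Pi)$ is the pair consisting of $p$ and the line through $z$ modulo $p$. Apart from zero rows and columns, $\mathbf A_\rho(\Lambda)$ is obtained from $\mathbf B$ by keeping one random class for each $p$. Because of the colouring, the choices for rows and for columns are independent.

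Let $W$ be the diagonal matrix with entries $(p+1)^{-1/2}$. A subscript $\mathfrak c$ denotes restriction to a class of rows, and a superscript $\mathfrak c'$ restriction to a class of columns. We show that each class has little influence, and that the averaged matrix is small.

\begin{Lemma}\label{classes}
We have $\|\mathbf B_{\mathfrak c}W\|^2\ll LJ^K$, $\|W\mathbf B^{\mathfrak c'}\|^2\ll LJ^K$ and $\|\mathbf B_{\mathfrak c}^{\mathfrak c'}\|\ll1$.
\end{Lemma}

\begin{proof}
Split $\mathbf B$ into two parts according to $\cE=1_{s=0}-\cK$. For a row of either part, let $S_1$ be the sum of the absolute values of its entries, weighted by $1/p'$. Let $S_2$ be the largest sum of the absolute values of its entries in a single class. We will show that
\[
S_1\ll LJ^K,\ \ S_2\le1\quad\text{(first part)},\qquad S_1\le Y^{o(1)},\ \ S_2\le Y^{-1+o(1)}\quad\text{(second part)}.
\]
The same bounds hold for columns by symmetry. For each part, Schur's test bounds the two squared norms in the lemma by $\max S_1\max S_2$ and the last norm by $\max S_2$, so this suffices.

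Fix a row $(z,\Pi)$. A nonzero entry in it has $\Pi=Da$, and its column $(z',Dp'b')$ satisfies
\begin{equation}\label{step}
z'=jz+Dtz^*,\qquad j+Dt\rho_z=\phi(z')/\phi(z)=O(1).
\end{equation}

In the first part $Dt=Dp'b'-\Pi$, and $\Pi$ is coprime to $p'b'$. Suppose that two entries, with data $(D,b',j)$ and $(\tilde D,\tilde b',\tilde j)$, lie in one class. In both of them $Dt\equiv-\Pi\not\equiv0\pmod{p'}$, so $j\equiv\tilde j\pmod{p'}$. Subtracting the two instances of \eqref{step} and dividing by $p'$ gives
\[
\|(Db'-\tilde D\tilde b')\rho_z\|\ll1/p'.
\]
Both $D$ and $\tilde D$ divide $\Pi/p$ with quotient $Y^{o(1)}$. Hence so does $(D,\tilde D)$, and $Db'-\tilde D\tilde b'=s\cdot(D,\tilde D)$ with $|s|\le Y^{o(1)}$. By \eqref{generic}, $s=0$. So the two columns have the same label. Then $j-\tilde j=O(1)$, which forces $j=\tilde j$. This proves $S_2\le1$.

For $S_1$, fix $D$ and $b'$. The conditions $z'\in\Lambda_q$ for $q\mid b'$ confine $j$ to at most one class modulo $b'$, which does not depend on $p'$. By \eqref{step}, $p'D\rho_z$ then lies modulo $1$ in a fixed interval of length $O(1/b')$.

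By Dirichlet's theorem and \eqref{generic}, $D\rho_z$ is within $s^{-2}$ of a reduced fraction with denominator $s\in(Y^{1/10},Y^{1/3}]$. So any $s$ consecutive integers contain $O(s/b')$ possible values of $p'$. As $Y/b'<p'\le2Y/b'$, there are $O(Y/b'^2)$ values in all, and they contribute $O(1/b')$ to $S_1$. Summing over $b'$ and $D$ gives $S_1\ll LJ^K$.

In the second part the entries are at most $R^2/H=Y^{-1+o(1)}$. For each $D$ and $a'$ there are $O(Y)$ choices of $z'$ by \eqref{step}, so $S_1\le Y^{o(1)}$. Once the class and $D$ are fixed, $z'$ is a primitive point of a lattice of index $Dp'$, and it lies in a symmetric convex set of area $O(\Delta Y)$. There are $O(1+Y/p')=Y^{o(1)}$ such points. There are also $Y^{o(1)}$ choices of $D$ and $b'$. Hence $S_2\le Y^{-1+o(1)}$.
\end{proof}

\begin{Lemma}\label{averaged}
We have $\|W\mathbf BW\|\ll1$.
\end{Lemma}

\begin{proof}
Let $\mathbf B(D)$ be the part of $\mathbf B$ with $(\Pi,\Pi')=D$. Each index occurs in at most $(J+1)^K$ of these parts. By the choice of $R$, it suffices to prove
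\begin{equation}\label{oneD}
\|W\mathbf B(D)W\|\ll L^{K+2}R^{-1/2}.
\end{equation}

All $z$ occurring in $\mathbf B(D)$ lie in $\bigcap_{q\mid D}\Lambda_q$. If $z_0$ is one of them, this lattice has basis $z_0,Dz_0^*$. Its points $jz_0+tDz_0^*$ in $\mathcal Z_\rho$ satisfy
\[
\max\big(|t|/Y,\ |j+tD\rho_{z_0}|\big)\ll1.
\]
The left side is a norm on $\mathbb R^2$ whose unit ball has area $4Y$. By \eqref{generic} it is at least $Y^{-0.9}$ on nonzero integer vectors. In a reduced basis our points therefore have coordinates $|x_i|\le Z_i$, with $Z_1Z_2\asymp Y$ and $Z_2\le Z_1\ll Y^{0.9}$, and $\det(z,z')/D=x_1x_2'-x_2x_1'$.

Let $\psi(\theta)$ be the norm of the matrix $\e(\theta(x_1x_2'-x_2x_1'))$ on this box. It is a tensor product of two matrices of equal norm, so Schur's test gives
\[
\psi(\theta)\ll\sum_{|x|\le2Z_2}\min(Z_1,\|\theta x\|^{-1}).
\]
By an \emph{arc} we mean the set of $\theta=h/q+\zeta$ with $|\zeta|\le Y^{-0.99}$, where $(h,q)=1$ and $q\le Y^{0.01}$. On an arc, separating the multiples of $q$ gives
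\[
\psi(\theta)\ll Y^{0.9}+\frac Lq\min(Y,|\zeta|^{-1}).
\]
Off the arcs, $\theta$ is within $q^{-2}$ of a reduced fraction with $Y^{0.01}<q\le Y^{0.99}$. Vinogradov's lemma then gives $\psi(\theta)\ll(Z_2/q+1)(Z_1+qL)\ll LY^{0.99}$.

Put $\widehat\cE(\theta)=\sum_s\cE(s)\e(-s\theta)$. Fractions with denominator at most $R$ are $R^{-2}$-separated. Summing geometric series, we find that $\widehat\cE\ll1$ everywhere, and that $\widehat\cE\ll H|\zeta|+R^4/H$ on the arcs with $q\le R$. So $\Psi=|\widehat\cE|\psi$ satisfies
\[
\Psi\ll\frac{LY}{\max(q,R)}\quad\text{on the arcs},\qquad\Psi\ll LY^{0.99}\quad\text{off the arcs}.
\]

On an arc, factor $q=q_+q_-$ into its red and blue parts and put $\Theta=(q_-/q_+)^{1/2}$. Off the arcs put $\Theta=1$. We claim that if $a=pb$ is red, then
\begin{equation}\label{coset}
\sum_{j\bmod b}(\Psi\Theta)(\theta+j/b)\ll LYR^{-1/2}\qquad\text{for all }\theta.
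\end{equation}
The points off the arcs contribute $Y^{0.99+o(1)}$. If two of the points lie on arcs, the centres differ by exactly the same multiple of $1/b$ as the points do, because $1/(qq'b)>2Y^{-0.99}$. Since $b$ is squarefree, it follows that for each $d\mid b$ at most $d$ of the points lie on arcs with $(q,b)=d$.

For $d=1$, such a point contributes $\ll LYq^{1/2}/\max(q,R)\le LYR^{-1/2}$. For $d>1$ we have $q_+\ge d>Q_*$, and each point contributes $\ll LYd^{-3/2}$. As $b$ has $O(1)$ divisors, this proves \eqref{coset}. The same bound holds for blue $b$ with $\Theta^{-1}$ in place of $\Theta$.

Now take vectors $f,f'$ and put
\[
F(z,\theta)=\sum_a\frac{\eta_+(a)f(z,Da)}{\sqrt{p+1}}\e(a\theta),\qquad F'(z',\theta)=\sum_{a'}\frac{\eta_-(a')f'(z',Da')}{\sqrt{p'+1}}\e(-a'\theta).
\]
By Fourier inversion and Cauchy--Schwarz,
\begin{align*}
|f^{\mathsf T}W\mathbf B(D)Wf'|&=\Big|\int_0^1\widehat\cE(\theta)\sum_{z,z'}\e\Big(\theta\frac{\det(z,z')}D\Big)F(z,\theta)F'(z',\theta)\,d\theta\Big|\\
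&\le\Big(\sum_z\int_0^1\Psi\Theta|F|^2\Big)^{1/2}\Big(\sum_{z'}\int_0^1\Psi\Theta^{-1}|F'|^2\Big)^{1/2}.
\end{align*}
For fixed $z$, split $F=\sum_bF_b$ according to $b=a/p$. By our choice of the lattices at the small primes there are $O(L^{K+1})$ terms. Each $F_b$ has period $1/b$. So \eqref{coset}, Parseval's identity and $pb>Y$ give
\[
\int_0^1\Psi\Theta|F_b|^2\ll\frac{LY}{bR^{1/2}}\sum_p\frac{|f(z,Dpb)|^2}p\le LR^{-1/2}\sum_p|f(z,Dpb)|^2.
\]
Applying Cauchy--Schwarz in $b$, and arguing in the same way for $F'$, we obtain \eqref{oneD}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{random}]
We use the matrix Chernoff inequality \cite[Theorem~1.1]{Tr} in the following form. If $P_i$ are independent positive semidefinite $d\times d$ matrices with $\|P_i\|\le\varrho$, then
\[
\Prob\Big(\Big\|\sum_iP_i\Big\|>t\Big)\le d\,2^{-t/\varrho}\qquad\text{for }t\ge6\Big\|\sum_i\E P_i\Big\|.
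\]
Let $\mathbf C$ be a fixed matrix with the same row indices as $\mathbf B$ and at most $G$ columns. Let $\widetilde{\mathbf C}$ be obtained by keeping one random class $\mathfrak c(p)$ of rows for each $p$. Then $\widetilde{\mathbf C}^{\mathsf T}\widetilde{\mathbf C}=\sum_p\mathbf C_{\mathfrak c(p)}^{\mathsf T}\mathbf C_{\mathfrak c(p)}$ has expectation $\mathbf C^{\mathsf T}W^2\mathbf C$. So with probability at least $1-G2^{-L}$,
\[
\|\widetilde{\mathbf C}\|^2\le6\|W\mathbf C\|^2+L\max_{\mathfrak c}\|\mathbf C_{\mathfrak c}\|^2.
\]

First select the columns, and apply the transposed inequality to $W\mathbf B$ and to each of the at most $G$ nonempty matrices $\mathbf B_{\mathfrak c}$. Then select the rows, and apply the inequality once more. Outside an event of probability $3G^22^{-L}$ we obtain
\begin{align*}
\|\mathbf A_\rho(\Lambda)\|^2\ll\|W\mathbf BW\|^2&+L\max_{\mathfrak c'}\|W\mathbf B^{\mathfrak c'}\|^2\\
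&+L\max_{\mathfrak c}\|\mathbf B_{\mathfrak c}W\|^2+L^2\max_{\mathfrak c,\mathfrak c'}\|\mathbf B_{\mathfrak c}^{\mathfrak c'}\|^2.
\end{align*}
By Lemmas~\ref{classes} and~\ref{averaged}, the right side is $O(L^2J^K)$. The total probability of failure is at most $e^{-L}+3G^22^{-L}\le e^{-L/2}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BHJ} A.~D. Barbour, L. Holst and S. Janson, \emph{Poisson Approximation}, Oxford Univ. Press, 1992.
\bibitem{BR} V. Bergelson and F.~K. Richter, Dynamical generalizations of the prime number theorem and disjointness of additive and multiplicative semigroup actions, \emph{Duke Math. J.} 171 (2022), 3133--3200.
\bibitem{CR} D. Charamaras and F.~K. Richter, Asymptotic independence of $\Omega(n)$ and $\Omega(n+1)$ along logarithmic averages, arXiv:2412.17583.
\bibitem{Ha} A.~J. Harper, Two new proofs of the Erd\H os--Kac theorem, with bound on the rate of convergence, by Stein's method for distributional approximations, \emph{Math. Proc. Cambridge Philos. Soc.} 147 (2009).
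\bibitem{HR} H.~A. Helfgott and M. Radziwi\l\l, Expansion, divisibility and parity, arXiv:2103.06853.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{LWW} G. L\"u, Z. Wang and J. Wu, On the Hardy--Littlewood--Chowla conjecture, arXiv:2610.20242.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, Multiplicative functions in short intervals, \emph{Ann. of Math.} 183 (2016).
\bibitem{Mo} H.~L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. 227, Springer, 1971.
\bibitem{O1} OpenAI, Ordinary two-point correlations of multiplicative functions, preprint, 2026, github.com/openai/math.
\bibitem{O2} OpenAI, The Poisson--Dirichlet law for prime predecessors, preprint, 2026, github.com/openai/math.
\bibitem{O3} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 2026, github.com/openai/math.
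\bibitem{Pi} C. Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, arXiv:2310.19357.
\bibitem{Ri} F.~K. Richter, A new elementary proof of the Prime Number Theorem, \emph{Bull. Lond. Math. Soc.} 53 (2021).
\bibitem{RV} M. Rudelson and R. Vershynin, Sampling from large matrices: an approach through geometric functional analysis, \emph{J. ACM} 54 (2007).
\bibitem{Se} A. Selberg, Note on a paper by L.~G. Sathe, \emph{J. Indian Math. Soc.} 18 (1954).
\bibitem{Sh} I.~E. Shparlinski, Modular hyperbolas, \emph{Jpn. J. Math.} 7 (2012).
\bibitem{Tao} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016).
\bibitem{Tr} J.~A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012).
\bibitem{X} \emph{Two-point Chowla and multiplicative functions at shifted primes}, preprint, arXiv:2612.15815.
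\bibitem{Wa} M.~N. Walsh, Shifted convolutions of divisor functions, arXiv:2610.40439.
\bibitem{WY} B. Wang and S. Yi, Dynamical generalizations of the two-point Chowla conjecture, arXiv:2610.16394.
\end{thebibliography}

\end{document}
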